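\documentclass[10pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\OO}{\mathscr{O}}
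\newcommand{\WW}{\mathcal{W}}
\newcommand{\Sch}{\mathsf{Sch}}
\newcommand{\Zar}{\textnormal{Zar}}
\newcommand{\h}{\textnormal{h}}
\newcommand{\eh}{\textnormal{eh}}
\newcommand{\cdh}{\textnormal{cdh}}
\newcommand{\rh}{\textnormal{rh}}
\newcommand{\qfh}{\textnormal{qfh}}
\newcommand{\rig}{\textnormal{rig}}
\newcommand{\red}{\textnormal{red}}

\title{Cohomological h-descent for Witt differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020\,\emph{Mathematics Subject Classification}. 14F30 (primary); 14F40, 13F35 (secondary)}

\begin{document}

\begin{abstract}
We prove that the rational de~Rham--Witt sheaves satisfy cohomological descent for the $\h$-topology on every scheme of finite type over a perfect field of characteristic $p$, and more generally over a quasi-excellent base of characteristic $p$ and finite dimension. Neither resolution of singularities nor a regularity hypothesis is needed. As a consequence, Illusie's de~Rham--Witt complex computes the rigid cohomology of an arbitrary proper variety together with its slope decomposition.
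\end{abstract}

\maketitle

\section{Introduction}

K\"ahler differentials lose most of their good properties on singular varieties. In characteristic $0$, Huber and J\"order \cite{HJ14} repair this by sheafifying for Voevodsky's $\h$-topology \cite{Voe96}. This changes nothing on smooth varieties and leads to the Du~Bois complex on singular ones. In characteristic $p>0$ the same procedure kills all forms of positive degree, since Frobenius is an $\h$-cover \cite{HKK17}.

Ertl and Miller \cite{EM19} therefore study the sheaves $W\Omega^n_{\QQ}$ of rational Witt differentials, the terms of Illusie's de~Rham--Witt complex \cite{Ill79} tensored with $\QQ$. Their main theorem \cite[Thm.~5.3]{EM19} states that $W\Omega^n_{\QQ}(X)\cong W\Omega^n_{\QQ,\h}(X)$ for a regular variety $X$ over a perfect field $k$. They extend this to the higher cohomology of regular varieties assuming strong resolution of singularities \cite[\S3]{EM19}, and leave the unconditional statement open. For $n=0$ it is known, even on singular varieties, by work of Berthelot--Bloch--Esnault \cite{BBE07} and Bhatt--Scholze \cite{BS17}.

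In this article we prove the unconditional statement for all $n$, and we show that regularity is superfluous as well.

\begin{theorem*}[Thm.~\ref{thm:main}]
Let $S$ be a quasi-excellent Noetherian $\FF_p$-scheme of finite dimension, for example the spectrum of a field. Then $W\Omega^n_{\QQ}$ is an $\h$-sheaf on $\Sch(S)$, and
$$
H^i_{\Zar}(X,W\Omega^n_{\QQ})\cong H^i_{\h}(X,W\Omega^n_{\QQ,\h})
$$
for every $X\in\Sch(S)$ and all $i,n\geqslant 0$.
\end{theorem*}

In contrast with characteristic $0$, then, no correction is needed at the singularities. We prove more precisely that the sheaves $W_r\Omega^n$ satisfy $\h$-descent up to torsion whose exponent is independent of $r$. Inverting $p$ cannot be avoided: for $n\geqslant1$ the $\h$-sheafification of the integral sheaf $W\Omega^n$ on $\Sch(k)$ is exactly $W\Omega^n_{\QQ}$ (Corollary~\ref{cor:integral}).

Berthelot, Bloch and Esnault identify Witt vector cohomology with the part of rigid cohomology of slope $<1$, and they ask for a similar result for higher slopes \cite[Thm.~1.1 and \S1]{BBE07}. Nakkajima \cite{Nak12} describes these slopes by means of a smooth hypercover. Our theorem removes the hypercover. Write $K=\Frac W(k)$.

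\begin{theorem*}[Thm.~\ref{thm:rigid}]
For every proper $k$-scheme $X$ one has
$$
H^i_{\rig}(X/K)\cong H^i(X,W\Omega^{\bullet}_{\QQ})\quad\text{and}\quad H^i_{\rig}(X/K)^{[n,n+1)}\cong H^{i-n}(X,W\Omega^n_{\QQ}).
$$
\end{theorem*}

There is also a version with compact supports. Both theorems hold over $k$ for the saturated de~Rham--Witt complex of Bhatt--Lurie--Mathew \cite{BLM21}, \cite{Ill21}, which we show to be isogenous to the classical one (Proposition~\ref{prop:saturated}). A further consequence is Grauert--Riemenschneider vanishing for $W_r\Omega^d$ up to a power of $p$ independent of $r$, for every proper birational morphism of $d$-dimensional varieties (Corollary~\ref{cor:GR}). For a smooth source, Baudin \cite[Thm.~A]{Bau25} proved this vanishing in the limit over $r$. He obtained the uniform statement when $d\leqslant3$ or the target is projective with isolated singularities.

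Where \cite{EM19} extends $W\Omega^n_{\QQ}$ from regular schemes by a right Kan extension, we use a left Kan extension. It produces a complex $\LL^n$ which on affine schemes has no cohomology in positive degrees. We show that the $\h$-topology is generated by Zariski covers, reductions, and the base changes of two kinds of morphisms between \emph{smooth} schemes: the blow-up of the origin in $\A^2$ and the quotient of $\A^m$ by the symmetric group. Descent for $\LL^n$ along these comes down to computations with polynomial rings, so $\LL^n$ is an $\h$-sheaf. Alterations then show that $\LL^n$ has no cohomology in negative degrees either, and the theorem follows.

Several ideas are borrowed. The use of Frobenius to remove nilpotents and higher homotopy groups comes from \cite[Prop.~2.1]{BBE07} and \cite[\S11]{BS17}. Derived pull-backs of a regular blow-up were used by Kerz--Strunk--Tamme \cite{KST18}, and by Land--Tamme \cite{LT19} to prove $\cdh$-descent for truncating invariants. Results of a similar kind are known for invariants built from topological Hochschild homology: nil-invariance up to isogeny \cite[Thm.~C]{AMMN22}, $\cdh$-descent for rational syntomic cohomology \cite{ElM23}, and $\h$-descent for $K(1)$-local $\mathrm{TR}$ \cite{Mat21}. Our proofs do not depend on these results.

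\section{Preliminaries and notation}

All schemes are separated $\FF_p$-schemes and $k$ is a perfect field of characteristic $p$. The base scheme $S$ is Noetherian, and $\Sch(S)$ is the category of $S$-schemes of finite type. We write $D(\ZZ)$ and $D(\QQ)$ for the derived $\infty$-categories, indexed cohomologically. Sheaves with values in them are required to satisfy descent for covering sieves; we do not assume hyperdescent.

\subsection{Grothendieck topologies}

We use three facts about the $\h$-topology on $\Sch(S)$.
\begin{itemize}
\item[(H1)] Proper surjections and Zariski covers are $\h$-covers. Every $\h$-cover of $X$ is refined by a family $\{U_i\to Y\to X\}$ with $Y\to X$ proper surjective and $\{U_i\}$ a finite open cover of $Y$ \cite[Thm.~4.1]{GL01}.
\item[(H2)] The valuation rings $V$ over $S$ with algebraically closed fraction field form a conservative family of points. The stalk at $V$ of the sheaf associated with $X$ is $X(V)$ \cite{GL01}, \cite[\S2]{GK15}.
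\item[(H3)] If $S$ is quasi-excellent, every $X\in\Sch(S)$ has an $\h$-cover by regular affine schemes, by Gabber's theorem \cite[Exp.~VII, Thm.~1.1]{ILO14}. Over $k$ this follows from de~Jong's theorem \cite{dJ96}, and the cover can be taken of dimension at most $\dim X$.
\end{itemize}

\begin{definition}
Let $\G$ be a $D(\QQ)$-valued presheaf on $\Sch(S)$. A sieve on $X$, or a family generating it, is a {\bf $\G$-cover} if $\G$ satisfies descent for its pull-back along every morphism $X'\to X$.
\end{definition}

For a single morphism this means descent for the \v{C}ech nerve after every base change. The following is standard.

\begin{lemma}\label{lem:covers}
\begin{enumerate}
\item The $\G$-covers form a Grothendieck topology.
\item Let $Y\to X$ be a morphism. Suppose that $\G|_{\Sch(X)}$ can be built by finite limits and retracts from presheaves $\G(-\times_XT)$, where $T\to X$ factors through $Y$. Then $Y\to X$ is a $\G$-cover.
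\end{enumerate}
\end{lemma}

\begin{proof}
(i) Only the local character needs an argument. Let $U$ and $U'$ be sieves on $X$ such that $U$ is a $\G$-cover and $U'$ becomes one on every member of $U$. Extend $\G$ to presheaves of spaces by sending colimits to limits. Writing $U$ and $U'$ as colimits of representable presheaves, we see that $\G$ inverts both projections from $U\times_XU'$. As it inverts $U\to X$, it inverts $U'\to X$. The same holds after base change.

(ii) The morphism $Y\to X$ acquires a section over $T$, so $\G(-\times_XT)$ satisfies descent for all its base changes. This property passes to limits and retracts.
\end{proof}

\subsection{Generators of the $\h$-topology}

Let $\beta\colon\widetilde{\A}^2\to\A^2$ be the blow-up of the origin, and let $\sigma_m\colon\A^m\to\A^m$ be given by the elementary symmetric polynomials. Both are taken over $\FF_p$.

\begin{proposition}\label{prop:generators}
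Let $\tau$ be a topology on $\Sch(S)$ finer than the Zariski topology. Suppose that for every affine $X\in\Sch(S)$ the following are $\tau$-covers: the reduction $X_{\red}\to X$, the base change of $\beta$ along any $X\to\A^2$, and the base change of $\sigma_m$ along any $X\to\A^m$. Then $\tau$ is finer than the $\h$-topology.
\end{proposition}

\begin{proof}
The two standard charts of $\widetilde\A^2$ give the following.
\begin{itemize}
\item[$(\ast)$] For $f,g\in A$, the scheme $\Spec A$ has a $\tau$-cover by two affine schemes on each of which one of $f,g$ divides the other.
\end{itemize}

\emph{Step 1. Every $X$ has a $\tau$-cover by integral affine schemes.} We may assume that $X=\Spec A$ is reduced and, by Noetherian induction, that the claim holds for its proper closed subschemes. If $X$ is neither empty nor integral, choose $f,g\neq0$ with $fg=0$. In an $A$-algebra in which $f$ divides $g$ we have $g^2=0$, and symmetrically. Hence the reduction of each scheme in $(\ast)$ maps to $V(f)$ or to $V(g)$. So $\{V(f),V(g)\}$ is a $\tau$-cover, and the induction hypothesis applies.

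\emph{Step 2. Finite surjections are $\tau$-covers.} It suffices to treat a finite surjection $\Spec B\to\Spec A$. Choose generators $b_1,\dots,b_s$ of the $A$-algebra $B$ and a monic $q\in A[t]$ which vanishes on all of them. By the hypothesis on $\sigma_{\deg q}$ and Step~1, $\Spec A$ is $\tau$-covered by spectra of domains $A'$ over which $q$ splits into linear factors. By surjectivity there is an $A$-algebra map from $B$ to an algebraic closure of $\Frac A'$. It sends each $b_i$ to a root of $q$, so it lands in $A'$. Thus this $\tau$-cover refines $\Spec B\to\Spec A$.

\emph{Step 3. Proper surjections $Y\to X$ are $\tau$-covers.} Call an $X$-scheme $T$ good if $Y\times_XT\to T$ is a $\tau$-cover. A scheme over a good scheme is good, and so is a scheme with a $\tau$-cover by good ones. By Noetherian induction we assume that all proper closed subschemes of $X$ are good. By Step~1 we may then assume that $X$ is integral, and it suffices to show that each non-empty affine open $\Spec A\subset X$ is good.

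Choose a point of the generic fibre of $Y$ with values in a finite extension $L$ of $\Frac A$, and a finite $A$-subalgebra $A'\subset L$ with fraction field $L$. The closure of this point in $Y\times_X\Spec A'$ is proper and birational over $\Spec A'$. By \cite[I, Cor.~5.7.12]{RG71} it is dominated by the blow-up of a non-zero ideal $I\subset A'$. Apply Step~2, then $(\ast)$ repeatedly to generators of $I$, and then Step~1. This gives a $\tau$-cover of $\Spec A$ by integral affine $A'$-schemes $T$ on which $I\OO_T$ is principal. If $I\OO_T\neq0$, then $T$ maps to the blow-up and hence to $Y$, so $T$ is good. If $I\OO_T=0$, then $T$ maps to a proper closed subscheme of $X$ because $I\cap A\ne0$, so $T$ is again good.

The proposition now follows from (H1).
\end{proof}

\subsection{The de~Rham--Witt complex}

We recall some facts from \cite[I.1--I.2]{Ill79}. For an $\FF_p$-algebra $A$, the system $(W_r\Omega^{\bullet}_A)_{r\geqslant1}$ is the universal de~Rham $V$-pro-complex on $A$. Each $W_r\Omega^\bullet_A$ is generated by $W_r(A)$ as a differential graded algebra and commutes with filtered colimits in $A$. The restriction maps $R$ are surjective. On a scheme $X$ one obtains quasi-coherent $W_r\OO_X$-modules $W_r\Omega^n_X$, which are \'etale sheaves. We put $W\Omega^n=\varprojlim_rW_r\Omega^n$ and $W\Omega^n_{\QQ}=W\Omega^n\otimes\QQ$. On a Noetherian affine scheme $\Spec A$ the latter has global sections $W\Omega^n_A\otimes\QQ$ and no higher Zariski cohomology.

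Let $\varphi$ be the endomorphism of $W_r\Omega^n_A$ induced by the absolute Frobenius of $A$. It commutes with $R$ and $V$. The operator $F$ satisfies $\varphi R=p^nF$ and $FV=VF=p$. Hence the natural endomorphism $\psi=RV$ of $W_r\Omega^n_A$ satisfies
\begin{equation}\label{eq:isogeny}
\varphi\psi=\psi\varphi=p^{n+1}.
\end{equation}

The following d\'evissage is well known; compare \cite[\S3]{GH10}.

\begin{lemma}\label{lem:devissage}
Let $\mathscr D$ be a class of functors from smooth $\FF_p$-algebras to abelian groups. Assume that it contains all $\Omega^j$, and that with two terms of a short exact sequence it contains the third. Then it contains all $W_r\Omega^n$.
\end{lemma}

\begin{proof}
Let $B^j_r\subset Z^j_r\subset\Omega^j$ be the iterated boundaries and cycles, with $B^j_0=0$ and $Z^j_0=\Omega^j$. The differential and the Cartier operator give exact sequences \cite[0.2.2]{Ill79}
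\begin{gather*}
0\to Z^j_1\to\Omega^j\to B^{j+1}_1\to0,\\
0\to B^j_1\to Z^j_{r+1}\to Z^j_r\to0,\qquad 0\to B^j_1\to B^j_{r+1}\to B^j_r\to0 .
\end{gather*}
Since $B^0_1=0$, induction on $j$ and then on $r$ shows that all $B^j_r$ and $Z^j_r$ lie in $\mathscr D$. We conclude by the exact sequence \cite[I, Cor.~3.9]{Ill79}
\begin{equation}\label{eq:graded}
0\to\Omega^n/B^n_r\to\ker(W_{r+1}\Omega^n\to W_r\Omega^n)\to\Omega^{n-1}/Z^{n-1}_r\to0 .
\end{equation}
The sheaves $B^j_r$, $Z^j_r$, $\Omega^j/B^j_r$ and $\Omega^j/Z^j_r$ are locally free over $\OO$ acting through a power of Frobenius, so all these sequences are exact on affine schemes.
\end{proof}

We also need a trace for $\sigma_m$. Traces for finite morphisms of smooth schemes are constructed in \cite[II.1]{Gro85}, but this case has a direct proof.

\begin{lemma}\label{lem:trace}
Let $\Lambda=\FF_p[e_1,\dots,e_m]\subset\Lambda'=\FF_p[t_1,\dots,t_m]$ be the ring of symmetric polynomials. For a finitely generated polynomial $\Lambda$-algebra $P$ put $P'=P\otimes_\Lambda\Lambda'$. There is a map $W_r\Omega^n_{P'}\to W_r\Omega^n_P$, natural in $P$, whose composite with $W_r\Omega^n_P\to W_r\Omega^n_{P'}$ is multiplication by $m!$ on $W_r\Omega^n_P$.
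\end{lemma}

\begin{proof}
Let $G$ be the symmetric group and $\Delta\in\ZZ[e_1,\dots,e_m]$ the discriminant. No prime number divides $\Delta$. The map $W_r\Omega^n_P\to W_r\Omega^n_{P[1/\Delta]}$ is injective by \eqref{eq:graded}, and $P[1/\Delta]\to P'[1/\Delta]$ is an \'etale cover. So $W_r\Omega^n_P\to W_r\Omega^n_{P'}$ is injective. It therefore suffices to show that the endomorphism $\sum_{g\in G}g^\ast$ of $W_r\Omega^n_{P'}$ takes values in $W_r\Omega^n_P$. Naturality is then automatic.

Write $P=\Lambda[z_1,\dots,z_s]$ and let $\tilde P=\ZZ[e,z]\subset\tilde P'=\ZZ[t,z]$. A $G$-invariant differential form on $\tilde P'$ lies in $\Omega^{\bullet}_{\tilde P}[1/\Delta]$ by Galois descent. It also lies in $\Omega^{\bullet}_{\tilde P}\otimes\QQ$, because in characteristic $0$ the invariant forms of a reflection group are the forms on its ring of invariants \cite{Sol63}. By Gauss's lemma it lies in the free module $\Omega^\bullet_{\tilde P}$. So $\sum g^\ast$ maps $\Omega^\bullet_{\tilde P'}$ into the subcomplex $\Omega^\bullet_{\tilde P}$. The claim follows from the isomorphism $W_r\Omega^n_{C/p}\cong H^n(\Omega^\bullet_C/p^r)$, which is natural in the smooth $\ZZ$-algebra $C$ (\cite[III.1.4]{IR83} together with \cite[II.1.4]{Ill79}).
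\end{proof}

\section{Derived Witt differentials}

In this section we extend Witt differentials from polynomial algebras to all schemes by left Kan extension. We show that the rationalized extension is an $\h$-sheaf without cohomology in negative degrees.

\subsection{The left Kan extension of Witt differentials}

By an {\bf animated algebra} we mean a simplicial commutative algebra up to weak equivalence. A functor $M$ from finitely generated polynomial $\FF_p$-algebras to abelian groups extends uniquely to a functor $LM$ from animated $\FF_p$-algebras to $D(\ZZ)$ which preserves sifted colimits. Natural transformations extend as well, and short exact sequences give fibre sequences. The same holds over any base ring. For instance $L\Omega^j$ is the $j$-th derived exterior power of the cotangent complex.

\begin{lemma}\label{lem:derived}
Let $A$ be an ordinary $\FF_p$-algebra.
\begin{enumerate}
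\item The complex $LW_r\Omega^n_A$ lies in degrees $\leqslant0$, and its $H^0$ is $W_r\Omega^n_A$.
\item If $A$ is regular and Noetherian, it is concentrated in degree $0$.
\item The functor $LW_r\Omega^n$ is a Zariski sheaf on affine schemes.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $P_\bullet\to A$ is a simplicial resolution by polynomial algebras, then $LW_r\Omega^n_A$ is the complex associated with $W_r\Omega^n_{P_\bullet}$. Its $H^0$ is the quotient $Q^n_r$ of $W_r\Omega^n_{P_0}$ by $d_0(\ker d_1)$. As the face map $d_0$ is surjective, these subgroups form differential graded ideals. They are stable under $R$ and $V$, and in degree $0$ they equal $W_r(\ker(P_0\to A))$. So $(Q^\bullet_r)_r$ is a de~Rham $V$-pro-complex with $Q^0_r=W_r(A)$. The universal property gives a map $W_r\Omega^\bullet_A\to Q^\bullet_r$. It is inverse to the obvious map, as both sides are generated by $W_r(A)$.

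(ii) The condition that $LM(A)\to M(A)$ be an equivalence for all smooth $A$ holds for $M=\Omega^j$, hence for $M=W_r\Omega^n$ by Lemma~\ref{lem:devissage}. A regular Noetherian $\FF_p$-algebra is a filtered colimit of smooth ones \cite{Pop86}.

(iii) This holds for $L\Omega^j$, which commutes with localization. Apply Lemma~\ref{lem:devissage}.
\end{proof}

To obtain bounds that are uniform in $r$, we take the product over $r$ rather than the limit.

\begin{definition}
The {\bf derived Witt differentials} of degree $n$ of an animated algebra $A$ are
$$
\LL^n(A):=\Big(\prod_{r\geqslant1}LW_r\Omega^n_A\Big)\otimes\QQ\ \in D(\QQ).
$$
\end{definition}

Descent for a finite open cover is expressed by a finite limit, so $\LL^n$ is a Zariski sheaf on affine schemes. We extend it uniquely to a Zariski sheaf on all schemes. Products of abelian groups are exact, so for an ordinary algebra $A$ Lemma~\ref{lem:derived} gives
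\begin{equation}\label{eq:connective}
H^i\LL^n(A)=0\quad(i>0),\qquad H^0\LL^n(A)=\Big(\prod_rW_r\Omega^n_A\Big)\otimes\QQ .
\end{equation}

\begin{lemma}\label{lem:nil}
\begin{enumerate}
\item The functor $\LL^n$ inverts nilpotent closed immersions.
\item If $A$ is an animated algebra with $\pi_iA=0$ for $i\gg0$, then $\LL^n(A)\simeq\LL^n(\pi_0A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The relation \eqref{eq:isogeny} extends to $LW_r\Omega^n$, and its exponent does not depend on $r$. So $\LL^n$ inverts the Frobenius of every simplicial $\FF_p$-algebra. Let $u\colon A\to A'$ be a termwise surjection of simplicial algebras whose kernel is killed by the $e$-th power of Frobenius. There is $v\colon A'\to A$ such that $vu$ and $uv$ are the $e$-th powers of Frobenius. Hence $\LL^n$ inverts $u$. This proves (i).

For (ii), let $A$ be a simplicial algebra with $\pi_iA=0$ for $i>j$, where $j\geqslant1$. Let $N_m=\bigcap_{i\geqslant1}\ker d_i\subset A_m$ be the normalized complex, with differential $d_0$. Its cycles $Z$ and boundaries $B$ in degree $j$ are ideals of $A_j$. For $x,y\in Z$ the element $s_0x\cdot(s_0y-s_1y)$ lies in $N_{j+1}$ and has boundary $xy$. So $Z^2\subset B$. Define simplicial ideals $J\subset I\subset A$ by
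\begin{align*}
I_m&=\{x\in A_m \mid \theta^\ast x=0\text{ for all }\theta\colon[j-1]\to[m]\},\\
J_m&=\{x\in I_m \mid \theta^\ast x\in B\text{ for all }\theta\colon[j]\to[m]\}.
\end{align*}
Both vanish in degrees $m<j$ and contain $N_m$ for $m>j$, while $I_j=Z$ and $J_j=B$. It follows that $J$ is acyclic, that $A/I$ is the $(j-1)$-truncation of $A$, and that $I^2\subset J$. By the first paragraph, $\LL^n(A)\simeq\LL^n(A/J)\simeq\LL^n(A/I)$. We conclude by induction on $j$.
\end{proof}

\subsection{Descent results for derived Witt differentials}

\begin{lemma}\label{lem:blowup}
Let $X\to\A^2$ be a morphism of schemes. Let $\widetilde X$, $Z$ and $E=\PP^1_Z$ be the ordinary base changes of $\widetilde\A^2$, of the origin and of the exceptional curve. Then
$$
\LL^n(X)\xrightarrow{\ \sim\ }\LL^n(\widetilde X)\times_{\LL^n(E)}\LL^n(Z).
$$
\end{lemma}

\begin{proof}
We may assume that $X=\Spec A$. Let $\A^2=\Spec\Lambda$ and let $U_1,U_2$ be the standard charts of $\widetilde\A^2$. The schemes $\A^2$, $U_1$, $U_2$, $U_1\cap U_2$ and their fibres over the origin form a cube of affine $\Lambda$-schemes, all smooth over $\FF_p$. Let $(C_v)_v$ be the cube of their coordinate rings. By Zariski descent we have to show that the cube $\LL^n(A\otimes_\Lambda C_v)$ is cartesian.

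The cube $\Omega^j_{C_v}$ is cartesian in $D(\ZZ)$ for every $j$. This is the blow-up formula for Hodge cohomology. It follows from $R\beta_\ast\OO=\OO$, from $R\beta_\ast\Omega^2=\Omega^2$, and from the exact sequence $0\to\beta^\ast\Omega^1_{\A^2}\to\Omega^1_{\widetilde\A^2}\to\Omega^1_{\PP^1}\to0$. By the K\"unneth formula, $\Omega^j_{P\otimes_\Lambda C_v}$ is cartesian for every finitely generated polynomial $\Lambda$-algebra $P$. By Lemma~\ref{lem:devissage}, so is $W_r\Omega^n_{P\otimes_\Lambda C_v}$.

Now consider the total fibre of the cube $LW_r\Omega^n_{A\otimes^L_\Lambda C_v}$ as a functor of the animated $\Lambda$-algebra $A$. It preserves sifted colimits, and it vanishes on each $P$ by Lemma~\ref{lem:derived}. So it vanishes identically, and $\LL^n(A\otimes^L_\Lambda C_v)$ is cartesian. For an ordinary algebra $A$ we have $\pi_i(A\otimes^L_\Lambda C_v)=0$ for $i>2$, since $\Lambda$ has global dimension $2$. Lemma~\ref{lem:nil}(ii) allows us to replace the derived tensor products by ordinary ones.
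\end{proof}

\begin{proposition}\label{prop:hsheaf}
For every Noetherian $S$, the presheaf $\LL^n$ is an $\h$-sheaf on $\Sch(S)$.
\end{proposition}

\begin{proof}
We check the hypotheses of Proposition~\ref{prop:generators} for the topology of $\LL^n$-covers. Any base change of a reduction is a nilpotent closed immersion, and its \v{C}ech nerve is constant. So reductions are $\LL^n$-covers by Lemma~\ref{lem:nil}(i).

For $X\to\A^2$, Lemma~\ref{lem:blowup} writes $\LL^n|_{\Sch(X)}$ as a fibre product of the presheaves $\LL^n(-\times_XT)$ with $T=\widetilde X,E,Z$. All three schemes map to $\widetilde X$ over $X$, since $\PP^1_Z\to Z$ has a section. So $\widetilde X\to X$ is an $\LL^n$-cover by Lemma~\ref{lem:covers}(ii).

Finally let $Y\to X$ be a base change of $\sigma_m$, and use the notation of Lemma~\ref{lem:trace}. The functors $LW_r\Omega^n_A$ and $LW_r\Omega^n_{A\otimes^L_\Lambda\Lambda'}$ of the animated $\Lambda$-algebra $A$ preserve sifted colimits. Hence the trace extends to a natural map from the second to the first, whose composite with the pull-back is $m!$. Moreover $\Lambda'$ is flat over $\Lambda$. After taking the product over $r$ and tensoring with $\QQ$, we find that $\LL^n|_{\Sch(X)}$ is a retract of $\LL^n(-\times_XY)$. This holds first on affine schemes, and then everywhere as both are Zariski sheaves. Lemma~\ref{lem:covers}(ii) applies again.
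\end{proof}

\subsection{Vanishing in negative degrees}

The complex $\LL^n(X)$ is not yet known to be bounded below, so we cannot compute it with a regular hypercover. We argue by induction on the dimension instead. The tool is the following known sequence; compare \cite[\S3.3]{CD19}.

\begin{lemma}\label{lem:galois}
Let $\G$ be a $D(\QQ)$-valued $\h$-sheaf on $\Sch(S)$. Let $Y\to X$ be proper and let $Z\subset X$ be a closed subscheme with preimage $E$. Suppose that a finite group $G$ acts on $Y$ over $X$, and that for each geometric point of $X\setminus Z$ its lifts to $Y$ form exactly one orbit. Then
$$
\G(X)\xrightarrow{\ \sim\ }\G(Y)^G\times_{\G(E)^G}\G(Z).
$$
\end{lemma}

\begin{proof}
Let $\QQ_{\h}(T)$ be the $\h$-sheaf of $\QQ$-vector spaces freely generated by $T$. Then $\G(T)$ is the complex of maps from $\QQ_{\h}(T)$ to $\G$. So it suffices to show that
$$
0\to\QQ_{\h}(E)_G\to\QQ_{\h}(Y)_G\oplus\QQ_{\h}(Z)\to\QQ_{\h}(X)\to0
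$$
is exact. We check this at a valuation ring $V$ as in (H2). A $V$-point of $X$ lies in $Z(V)$ if and only if its generic point maps to $Z$, and likewise for $E\subset Y$. By the valuative criterion of properness and the hypothesis, $(Y(V)\setminus E(V))/G\to X(V)\setminus Z(V)$ is bijective. This is the required exactness.
\end{proof}

\begin{proposition}\label{prop:negative}
Let $S$ be quasi-excellent of finite dimension and let $\G$ be a $D(\QQ)$-valued $\h$-sheaf on $\Sch(S)$. If $H^j\G(X)=0$ for $j<0$ and all regular affine $X$, then the same holds for all $X\in\Sch(S)$.
\end{proposition}

\begin{proof}
For a point $x\in X$ over $s\in S$ put $\delta(x)=\dim\overline{\{s\}}+\operatorname{trdeg}(\kappa(x)/\kappa(s))$. By the dimension inequality, $\delta$ drops strictly under proper specialization. It does not increase along morphisms, and it is preserved when the residue field extension is algebraic. For a subset $C\subset X$ let $\delta(C)$ be the maximum of $\delta$ on $C$, with $\delta(\varnothing)=-1$. Over a field, $\delta(X)=\dim X$.

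We use induction on $d=\delta(X)$, starting with the empty scheme. In the situation of Lemma~\ref{lem:galois}, if $\delta(Z)<d$ and $\delta(E)<d$, the induction hypothesis shows that
\begin{equation}\label{eq:injective}
H^j\G(X)\to H^j\G(Y)\quad\text{is injective for }j<0 .
\end{equation}
Take for $Y$ the disjoint union of the reduced irreducible components of $X$, and for $Z$ the union of their pairwise intersections. This reduces us to integral $X$.

\emph{Step 1. If $X$ is integral with $\delta(X)=d$, then \eqref{eq:injective} holds for every alteration $Y\to X$.} Here an alteration is a proper, surjective, generically finite morphism with integral source. Let $L$ be a normal closure of $\kappa(Y)/\kappa(X)$ and $G=\Aut(L/\kappa(X))$. The conjugates of $\Spec L\to Y$ define an $L$-point of the fibre product over $X$ of copies of $Y$ indexed by $G$. Its reduced closure is an alteration of $X$ with function field $L$. It dominates $Y$, and $G$ acts on it by permuting the factors. We may replace $Y$ by it.

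The complement in $Y\times_XY$ of the graphs of the elements of $G$ has empty generic fibre over $X$. So its image lies in a proper closed subset $Z\subset X$. Lemma~\ref{lem:galois} applies to this $Z$, and both $\delta(Z)$ and $\delta(E)$ are less than $d$.

Over a perfect field, de~Jong's theorem and Zariski descent would now finish the proof. In general (H3) is only local, and we add an argument in the style of Brown--Gersten \cite{BG73} and Voevodsky \cite{Voe10}.

\emph{Step 2.} Consider all classes $\alpha\in H^j\G(X)$ with $j<0$ and $X$ integral with $\delta(X)=d$. Call $\alpha$ {\bf $q$-negligible} if it vanishes outside a closed subset $C$ with $\delta(C)<q$. All classes are $(d+1)$-negligible, and $0$-negligible classes are zero. Let $0\leqslant q\leqslant d$ and assume that all classes are $(q+1)$-negligible. We show that they are $q$-negligible.

Suppose first that $X=U\cup U'$ with $U,U'$ non-empty open, and that $\alpha$ is $q$-negligible on both. We claim that it is so on $X$. We are free to delete closed subsets with $\delta<q$ from $X$, so we may assume that $\alpha$ vanishes on $U$ and on $U'$. Then $\alpha$ is the Mayer--Vietoris boundary of a class $\alpha'\in H^{j-1}\G(U\cap U')$. By assumption $\alpha'$ vanishes outside a closed subset $C\subset U\cap U'$ with $\delta(C)\leqslant q$. The set $\overline C\setminus C$ is closed in $X$ and has $\delta<q$. After deleting it, $C$ is closed in $X$. Now $X=U\cup(U'\setminus C)$, and $\alpha$ is the boundary of the restriction of $\alpha'$ to $(U\cap U')\setminus C$. So $\alpha=0$, and the claim is proved.

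Now let $\alpha$ be arbitrary. By (H3) and (H1) there is a proper surjection $f\colon Y\to X$ and a finite open cover of $Y$ each of whose members maps to $X$ through a regular affine scheme. Replacing $Y$ by the reduced closure of a closed point of the generic fibre, we may assume that $f$ is an alteration. The class $f^\ast\alpha$ vanishes on each member of the cover. By the claim it vanishes outside a closed subset $C\subset Y$ with $\delta(C)<q$. Then $f(C)$ is closed with $\delta(f(C))<q$, and Step~1 shows that $\alpha$ vanishes on $X\setminus f(C)$.
\end{proof}

\section{Properties of $\h$-Witt differentials}

We can now prove the main theorem and draw some consequences for singular varieties.

\subsection{Cohomological $\h$-descent}

We use the following observation. Let $M_r$ be abelian groups with $p^rM_r=0$. If $(\prod_rM_r)\otimes\QQ=0$, then a single power of $p$ kills all $M_r$. Indeed, otherwise there are indices $r_1<r_2<\cdots$ and elements of $M_{r_c}$ not killed by $p^c$, and these define an element of infinite order in the product.

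\begin{theorem}\label{thm:main}
Let $S$ be a quasi-excellent Noetherian $\FF_p$-scheme of finite dimension and let $n\geqslant0$.
\begin{enumerate}
\item For an $\h$-cover $\Spec B\to\Spec A$ in $\Sch(S)$, each cohomology group of
\begin{equation}\label{eq:cech}
0\to W_r\Omega^n_A\to W_r\Omega^n_B\to W_r\Omega^n_{B\otimes_AB}\to W_r\Omega^n_{B\otimes_AB\otimes_AB}\to\cdots
\end{equation}
is killed by a power of $p$ which is independent of $r$.
\item The presheaf $W\Omega^n_{\QQ}$ is an $\h$-sheaf on $\Sch(S)$. For all $X\in\Sch(S)$ and $i\geqslant0$ the canonical map $H^i_{\Zar}(X,W\Omega^n_{\QQ})\to H^i_{\h}(X,W\Omega^n_{\QQ,\h})$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:hsheaf} and Lemma~\ref{lem:derived}(ii), Proposition~\ref{prop:negative} applies to $\LL^n$. Together with \eqref{eq:connective} this shows that $\LL^n(A)$ is the group $(\prod_rW_r\Omega^n_A)\otimes\QQ$ placed in degree $0$, for every affine $\Spec A\in\Sch(S)$. By Zariski descent,
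\begin{equation}\label{eq:global}
\LL^n(X)\simeq\Big(\prod_rR\Gamma_{\Zar}(X,W_r\Omega^n)\Big)\otimes\QQ\qquad\text{for all }X\in\Sch(S).
\end{equation}
Let $C_r$ be the complex \eqref{eq:cech}. Descent for $\LL^n$ along $\Spec B\to\Spec A$ now says that $(\prod_rC_r)\otimes\QQ$ is exact. This gives (i).

As the restriction maps are surjective, the sequence of complexes
$$
0\to\varprojlim_rC_r\to\prod_rC_r\xrightarrow{1-R}\prod_rC_r\to0
$$
is exact. Hence $(\varprojlim_rC_r)\otimes\QQ$ is exact. This is the augmented \v{C}ech complex of $W\Omega^n_{\QQ}$ for the cover. Every $\h$-cover of an affine scheme is refined by a finite family of affine schemes, which we may replace by their disjoint union. So the Zariski sheaf $W\Omega^n_{\QQ}$ is an $\h$-sheaf. Cartan's criterion \cite[Tag~03F9]{Sta} shows that its higher $\h$-cohomology vanishes on affine schemes. For general $X$, both cohomologies are therefore computed by the \v{C}ech complex of a finite affine open cover.
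\end{proof}

\begin{remark}
The last step of the proof applies equally to the $\rh$-, $\cdh$-, $\eh$- and $\qfh$-topologies. Quasi-excellence and finite dimension enter only through Proposition~\ref{prop:negative}. As the argument inverts $p$, it does not address integral $\eh$-descent on smooth varieties, which \cite[\S3]{EM19} treats under resolution of singularities.
\end{remark}

For the $\h$-topology, the theorem determines the integral sheafification too.

\begin{corollary}\label{cor:integral}
For $n\geqslant1$ the $\h$-sheafification $W\Omega^n_{\h}$ of $W\Omega^n$ on $\Sch(k)$ is $W\Omega^n_{\QQ}$. In particular $H^i_{\h}(X,W\Omega^n_{\h})\cong H^i_{\Zar}(X,W\Omega^n)\otimes\QQ$ for all $X\in\Sch(k)$.
\end{corollary}

\begin{proof}
After twisting the $k$-structure on its source, the absolute Frobenius of $X$ is a finite surjection in $\Sch(k)$. Pull-back along it is $\varphi$. So the kernel and cokernel of $\varphi$ on the presheaf $W\Omega^n$ vanish $\h$-locally. Since $\varphi=p^nF$ on $W\Omega^n$ and $n\geqslant1$, the prime $p$ acts invertibly on $W\Omega^n_{\h}$. Thus $W\Omega^n_{\h}=W\Omega^n_{\QQ,\h}$, and Theorem~\ref{thm:main} applies.
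\end{proof}

\subsection{Consequences for singular varieties}

From now on we work over $k$, and cohomology is Zariski cohomology. For a closed subscheme $Z\subset X$ let $W_r\Omega^n_{(X,Z)}$ be the kernel of the surjection $W_r\Omega^n_X\to W_r\Omega^n_Z$. For $n=0$, part (i) below is contained in \cite[Thm.~2.4]{BBE07} and its proof.

\begin{corollary}\label{cor:GR}
Let $f\colon Y\to X$ be a proper morphism in $\Sch(k)$.
\begin{enumerate}
\item Suppose that $f$ is an isomorphism outside a closed subscheme $Z\subset X$ with preimage $E$. Then one power of $p$ kills, for all $r$, the cohomology sheaves of the cone of $W_r\Omega^n_{(X,Z)}\to Rf_\ast W_r\Omega^n_{(Y,E)}$.
\item Suppose that $X$ and $Y$ are integral of dimension $d$ and that $f$ is birational. Then one power of $p$ kills, for all $r$, the sheaves $R^if_\ast W_r\Omega^d_Y$ with $i>0$ as well as the kernel and cokernel of $W_r\Omega^d_X\to f_\ast W_r\Omega^d_Y$.
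\end{enumerate}
\end{corollary}

\begin{proof}
The sheaves are quasi-coherent over $W_r\OO_X$. So we may assume that $X$ is affine and pass to global cohomology, which lies in a range of degrees independent of $r$. Lemma~\ref{lem:galois} with trivial group gives $\LL^n(X)\simeq\LL^n(Y)\times_{\LL^n(E)}\LL^n(Z)$. Part (i) follows from \eqref{eq:global} and the observation before Theorem~\ref{thm:main}.

In (ii) we can choose $Z$ and $E$ of dimension less than $d$. An affine scheme of dimension less than $d$ has a smooth affine $\h$-cover on which $W_r\Omega^d$ vanishes, by (H3). So $\LL^d$ vanishes on it by Theorem~\ref{thm:main}(i) and \eqref{eq:global}. Hence $\LL^d(Z)=\LL^d(E)=0$ and $\LL^d(X)\simeq\LL^d(Y)$. We conclude as in (i).
\end{proof}

We write $H^i((X,Z),-)$ for the cohomology of the fibre of $R\Gamma(X,-)\to R\Gamma(Z,-)$. A superscript $[n,n+1)$ denotes the part of an isocrystal with slopes in this interval.

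\begin{theorem}\label{thm:rigid}
Let $X$ be a proper $k$-scheme.
\begin{enumerate}
\item There is a functorial isomorphism $H^i_{\rig}(X/K)\cong H^i(X,W\Omega^\bullet_{\QQ})$, compatible with Frobenius.
\item The spectral sequence $E_1^{n,j}=H^j(X,W\Omega^n_{\QQ})\Rightarrow H^{n+j}_{\rig}(X/K)$ degenerates at $E_1$, and $H^i_{\rig}(X/K)^{[n,n+1)}\cong H^{i-n}(X,W\Omega^n_{\QQ})$.
\item If $Z\subset X$ is a closed subscheme with complement $U$, then
$$
H^i_{\rig,c}(U/K)^{[n,n+1)}\cong H^{i-n}((X,Z),W\Omega^n_{\QQ}).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite{dJ96} there is a split proper hypercover $X_\bullet\to X$ by smooth proper $k$-schemes. Tsuzuki's proper descent theorem \cite{Tsu03} and the comparison theorems for smooth proper schemes \cite{Ber97}, \cite[II.1.4]{Ill79} give an isomorphism
$$
H^i_{\rig}(X/K)\cong H^i(X_\bullet,W\Omega^\bullet_{\QQ}).
$$
It is compatible with Frobenius and functorial in $X_\bullet\to X$; see \cite{Nak12} for this simplicial statement. A proper hypercover is an $\h$-hypercover. So Theorem~\ref{thm:main} gives $R\Gamma(X,W\Omega^n_{\QQ})\simeq R\Gamma(X_\bullet,W\Omega^n_{\QQ})$ for every $n$, and hence the same for $W\Omega^\bullet_{\QQ}$. Two such hypercovers have a common refinement, and morphisms lift to suitable hypercovers. This proves (i).

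Each $H^b(X_a,W\Omega^n_{\QQ})$ is finite-dimensional over $K$, and $\varphi$ acts on it with slopes in $[n,n+1)$ by \cite[II.3.5]{Ill79}. By the spectral sequence of the hypercover, the same holds for $H^j(X,W\Omega^n_{\QQ})$. The differentials in (ii) commute with $\varphi$ and connect disjoint ranges of slopes, so they vanish. This proves (ii).

For (iii), glue two copies of $X$ along $Z$. The resulting scheme $D$ is finite over $X$, hence proper. The inclusion $\iota\colon X\to D$ of the first copy has a retraction, and its complement is $U$. So $H^i_{\rig,c}(U/K)$ is the kernel of $\iota^\ast$ on $H^i_{\rig}(D/K)$. Apply Lemma~\ref{lem:galois} to the $\h$-sheaf $R\Gamma(-,W\Omega^n_{\QQ})$, the inclusion of the second copy, and the closed subscheme $\iota(X)$. It shows that $H^j((X,Z),W\Omega^n_{\QQ})$ is the kernel of $\iota^\ast$ on $H^j(D,W\Omega^n_{\QQ})$. Now use (ii) for $D$ and $X$.
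\end{proof}

Finally we turn to the saturated de~Rham--Witt complex, and recall what we need from \cite[\S\S2--5]{BLM21}. A Dieudonn\'e algebra $N$ is {\bf saturated} if it is $p$-torsion free and $F$ maps it bijectively onto $\{x\mid dx\in pN\}$. It then has an injective operator $V$ with $FV=VF=p$. Put $\WW_rN=N/(V^rN+dV^rN)$. The completion $\WW N=\varprojlim_r\WW_rN$ is saturated and has the same quotients $\WW_r$, and $N$ is {\bf strict} if $N=\WW N$. The complex $\WW\Omega^\bullet_A$ is initial among strict Dieudonn\'e algebras $N$ with a ring map $A\to N^0/VN^0$. Its quotients $\WW_r\Omega^n$ define quasi-coherent $W_r\OO$-modules. There is a natural map of $V$-pro-complexes $\gamma\colon W_r\Omega^\bullet_A\to\WW_r\Omega^\bullet_A$, which is an isomorphism for regular Noetherian $A$ \cite[Thm.~4.4.12]{BLM21}.

\begin{proposition}\label{prop:saturated}
For $X\in\Sch(k)$, the kernel and cokernel of $\gamma\colon W_r\Omega^n_X\to\WW_r\Omega^n_X$ are killed by a power of $p$ independent of $r$. Hence $W\Omega^\bullet_{X,\QQ}\cong\WW\Omega^\bullet_X\otimes\QQ$, and Theorems~\ref{thm:main} and~\ref{thm:rigid} hold over $k$ for the saturated complex.
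\end{proposition}

\begin{proof}
We may assume that $X=\Spec A$. Choose smooth affine $\h$-covers $\Spec B\to\Spec A$ and $\Spec B'\to\Spec(B\otimes_AB)$. By Theorem~\ref{thm:main}(i) for these two covers, some $p^c$ kills the kernel and cokernel of
\begin{equation}\label{eq:equalizer}
W_r\Omega^n_A\to\operatorname{Eq}\big(W_r\Omega^n_B\rightrightarrows W_r\Omega^n_{B'}\big)
\end{equation}
for all $r$. After doubling $c$, this also holds in the limit over $r$. The map \eqref{eq:equalizer} factors through $\gamma$, so $p^c$ kills the kernel of $\gamma$.

In the limit $\gamma$ commutes with $F$, because $V\gamma F=p\gamma=VF\gamma$. Let $M\subset\WW\Omega^\bullet_A$ be its image, and let $N$ consist of the elements with a $p$-power multiple in $M$. Then $N$ is a differential graded subalgebra stable under $F$ and $V$, and $\WW\Omega^\bullet_A/N$ is $p$-torsion free. So $N$ is a Dieudonn\'e algebra. It is saturated: if $x\in N$ and $dx\in pN$, then $x=Fy$ with $y\in\WW\Omega^\bullet_A$, and $py=Vx\in N$ shows that $y\in N$. The map $W(A)\to N^0$ induces $A\to N^0/VN^0$. So the universal property yields a section of $\WW N\to\WW\Omega^\bullet_A$. Thus $N^n$ surjects onto $\WW_r\Omega^n_A$, and it suffices to show that $p^cN^n\subset M^n$.

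The kernel of $W\Omega^n_A\to W\Omega^n_B$ is torsion and $N$ is torsion free. So $N^n\to\WW\Omega^n_B=W\Omega^n_B$ is injective. By functoriality its image lies in the equalizer of the two maps to $\WW\Omega^n_{B'}=W\Omega^n_{B'}$. For $x\in N^n$, the element $p^cx$ therefore has the same image as an element of $M^n$, and so it lies in $M^n$.
\end{proof}

\end{document}
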